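\documentclass[12pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amsthm,amssymb,enumerate,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\oF}{\overline{F}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\elli}{\mathrm{ell}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Gal}{\mathrm{Gal}}

\begin{document}

\title{The range of validity of the local character expansion:\\ the wildly ramified case}
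\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the conjecture of Hales and Moy--Prasad on the range of validity of the local character expansion fails for every wildly ramified $p$-adic group that is quasi-split, simply connected and absolutely almost simple. This includes groups for which $p$ is a very good prime, such as the ramified groups $\SU_3$ over $\mathbb{Q}_2$ and the ramified triality groups over $\mathbb{Q}_3$. The counterexamples are supercuspidal and of arbitrarily large depth. We give lower bounds, in terms of the ramification of the group, for the distance beyond the depth at which the expansion still fails and for the number of independent counterexamples. We also show that the homogeneity property of Waldspurger and DeBacker is false for these groups.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\mathbb{Q}_p$, $G$ be a connected semisimple group over $F$ with Lie algebra $\fg$, and $\pi$ be an irreducible smooth complex representation of $G(F)$. By Howe \cite{Howe} and Harish-Chandra \cite{HC}, the character of $\pi$ has an expansion
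\begin{equation}\label{LCE}
\Theta_\pi(\exp Z)=\sum_{\CO}c_{\CO}(\pi)\,\widehat{\mu}_{\CO}(Z)
\end{equation}
in Fourier transforms of nilpotent orbital integrals, valid on an unspecified neighborhood of $0$. Moy and Prasad \cite{MP1,MP2} attached to each point $x$ of the Bruhat--Tits building $\CB$ filtrations $G_{x,r}$ of $G(F)$ and $\fg_{x,r}$ of $\fg(F)$. They defined the depth $\rho(\pi)$ as the least $r\geq 0$ such that $\pi$ has a nonzero $G_{x,r+}$-fixed vector for some $x$. The \emph{Hales--Moy--Prasad conjecture} (see the introductions of \cite{MP1} and \cite{DeB}) predicts that \eqref{LCE} holds on $\fg_{x,\rho(\pi)+}$ for every $x\in\CB$. When the exponential does not converge there, it is to be replaced by a suitable substitute.

Waldspurger \cite{W95} proved the conjecture for representations of integral depth of a large class of groups, with restrictions on $p$. DeBacker \cite{DeB} proved it in every depth, under hypotheses that hold when $p$ is large with respect to the root datum. Both proofs go through a homogeneity property of invariant distributions, whose basic form is
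\begin{equation}\label{homog}
\mathrm{res}_{\mathcal{D}_{r+}}J(\fg_{r+})=\mathrm{res}_{\mathcal{D}_{r+}}J(\mathcal{N}).
\end{equation}
Here $\fg_{r+}=\bigcup_x\fg_{x,r+}$, $\mathcal{N}$ is the nilpotent cone, $J(\cdot)$ is the space of invariant distributions supported in a given set, and $\mathcal{D}_{r+}=\sum_x C_c(\fg(F)/\fg_{x,r+})$. Such results underlie the expansions of Kim--Murnaghan \cite{KM} and Adler--Korman \cite{AK}. For arbitrary $p$, Meyer and Solleveld \cite{MS} describe explicit sets on which characters are constant. Henniart and Vign\'eras \cite{HV} interpret \eqref{LCE}, for inner forms of $\mathrm{GL}_n$, as an identity between representations of a small open subgroup.

An absolutely almost simple group can be wildly ramified only if $p=2$ or $p=3$, and such groups are not covered by \cite{W95,DeB}. For many of them, $p$ is nevertheless harmless for the root system: the prime $2$ is good for $A_n$ and very good for $A_{2m}$, and the prime $3$ is very good for $D_4$. In this paper we show that wild ramification by itself makes the conjecture fail.

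\subsection{Main results}

\subsubsection{Wildly ramified groups}

From now on $G$ is quasi-split, simply connected and absolutely almost simple, and its splitting field is wildly ramified over $F$. Since wild inertia is a normal $p$-subgroup of the Galois group, we are in one of the following cases:
\begin{itemize}
\item $p=2$, and $G$ is of type ${}^2A_n$ ($n\geq2$), ${}^2D_n$ ($n\geq 4$) or ${}^2E_6$, attached to a ramified quadratic extension $E/F$;
\item $p=3$, and $G$ is of type ${}^3D_4$ or ${}^6D_4$, attached to a ramified cubic extension $E/F$.
\end{itemize}
Thus $E/F$ is always totally ramified of degree $p$. Let $q$ be the cardinality of the residue field of $F$, $v$ be the valuation of $\oF$ with $v(F^\times)=\mathbb{Z}$, and $W$ be the absolute Weyl group of $G$. For a uniformizer $\varpi_E$ of $E$ and a conjugate $\varpi_E'\neq\varpi_E$, we set
$$\delta=v(\varpi_E'/\varpi_E-1).$$
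The different of $E/F$ has valuation $(p-1)(\delta+1/p)$. Hence $\delta$ does not depend on the choices, and $\delta>0$ because $E/F$ is wild. If $E$ is generated by a $p$-th root of a uniformizer of $F$, then $\delta=v(p)/(p-1)$. In particular, $\delta$ is unbounded as $F$ varies.

\subsubsection{Characters of supercuspidal representations}

If the conjecture holds, a linear combination of characters of depth at most $r$ that vanishes near $1$ must vanish on every $G_{x,r+}$. Our main theorem contradicts this consequence, which involves no choice of exponential map.

\begin{thm}\label{thm main}
There is a point $y\in\CB$ such that, for every sufficiently large integer $N$, the following holds with $r=N+1/p$.
\begin{enumerate}
\item There exist finite direct sums $\Pi$, $\Pi'$ of irreducible supercuspidal representations of $G(F)$ of depth at most $r$ that are isomorphic on some compact open subgroup, but are not isomorphic on $G_{y,r+\delta}$.
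\item Let $\mathcal{V}_r$ be the space of linear combinations of supercuspidal characters of depth at most $r$ that vanish in a neighborhood of $1$. Then the restriction of $\mathcal{V}_r$ to $G_{y,r+}$ has dimension at least $(q^{\lceil\delta\rceil}-1)/\lvert W\rvert$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor HMP}
There are irreducible supercuspidal representations $\pi$ of $G(F)$, of arbitrarily large depth, for which the expansion \eqref{LCE} is not valid on $\fg_{y,\rho(\pi)+\delta}$. In particular, the Hales--Moy--Prasad conjecture is false for $G$.
\end{cor}

Since $\delta$ is unbounded, the conjecture cannot be repaired by adding to $\rho(\pi)$ a constant that depends only on $p$ and the root system. For the same reason, the number of terms that would have to be added to \eqref{LCE} on the conjectured domain is unbounded as $F$ varies, already for $\SU_3$.

\subsubsection{Homogeneity}

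The counterpart for orbital integrals reads as follows.

\begin{thm}\label{thm homog}
There exist $x,y\in\CB$ and $h\in C_c(\fg(F)/\fg_{x,(1/p)+})$ such that all the nilpotent orbital integrals of $h$ vanish, while its orbital integral at some regular elliptic element of $\fg_{y,1/p+\delta}$ is nonzero. In particular, \eqref{homog} is false for every $r\in 1/p+\mathbb{Z}$.
\end{thm}

\begin{rmk}
We do not claim that the gap $\delta$ is optimal. We do not treat representations of small depth, groups that are not simply connected, or inner forms that are not quasi-split.
\end{rmk}

\subsubsection{The idea of the proof}

We construct an endoscopic group $H$ of $G$, a central element $X_0$ of its Lie algebra $\fh$, and an elliptic element $Y$ of $\fh$ with $\langle X_0,Y\rangle=1$. Seen in $G$, the element $Y$ has depth at least $1/p+\delta$, and $X_0$ has depth at least $-1/p$ for the dual filtration. So the pairing is a unit although the two depths have a positive sum. This is where wild ramification is used.

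By Waldspurger's theorem on Fourier transforms \cite{W97}, the characters $Z\mapsto\psi(u\langle X_0,Z\rangle)$ of $\fh(F)$, for integral $u$, transfer to distributions on $\fg(F)$ of depth at most $1/p$. These characters all agree near $0$, but not at $Y$. A theorem of Kottwitz on transfer factors \cite{Ko} shows that the difference does not cancel in the transfer. We then pass to the group by lifting cusp forms through the exponential map, a device of Harish-Chandra \cite{HC} that was also used by Beuzart-Plessis \cite{BP}.

\subsection{Organization of the paper}

Section \ref{S prelim} collects the results that we quote on filtrations and on endoscopic transfer, and proves a stability lemma. In Section \ref{S elements} we construct $H$, $X_0$ and $Y$. Section \ref{S Lie} contains the harmonic analysis on the Lie algebra and the proof of Theorem \ref{thm homog}. Theorem \ref{thm main} and Corollary \ref{cor HMP} are proved in Section \ref{S group}.

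\section{Groups, filtrations and transfer}\label{S prelim}

We write $\fo$, $\fp$ and $\varpi$ for the ring of integers of $F$, its maximal ideal and a uniformizer, and we set $\Gamma=\Gal(\oF/F)$. The additive character $\psi$ of $F$ is chosen trivial on $\fp$ and nontrivial on $\fo$.

\subsection{Groups}

Fix a Borel subgroup $B$ of $G$ and a maximal torus $T\subset B$, both defined over $F$. Let $\Phi$ be the absolute root system of $T$; it is simply laced. We identify a cocharacter of $T$ with its derivative in $\ft(\oF)$, and a character with the corresponding linear form on $\ft(\oF)$.

Let $\chi:\fg\to\fc=\ft/W$ be the adjoint quotient. We denote by $\fg_{\elli}\subset\fg(F)$ the open set of regular semisimple elements with anisotropic centralizer. It meets no proper parabolic subalgebra defined over $F$.

Let $\langle\cdot,\cdot\rangle$ be the Killing form. The Fourier transform of $f\in C_c^\infty(\fg(F))$ is
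$$\widehat f(X)=\int_{\fg(F)}f(Z)\psi(\langle X,Z\rangle)\,dZ,$$
where $dZ$ is self-dual.

\subsection{Moy--Prasad filtrations}\label{S MP}

Our references are \cite{BT,MP1,Yu,KP}. For $r\geq0$, the lattice $\fg_{x,r}$ is the Lie algebra of the smooth model of $G$ attached to $G_{x,r}$. The definition is extended to all real $r$ by $\fg_{x,r+1}=\varpi\fg_{x,r}$. We view the dual filtration inside $\fg(F)$:
$$\fg^*_{x,-r}=\{X\in\fg(F)\mid \langle X,\fg_{x,r+}\rangle\subset\fp\},\qquad \fg^*_{-r}=\bigcup_{x\in\CB}\fg^*_{x,-r}.$$
Over finite extensions of $F$ we keep the valuation $v$. We will use the following standard facts.

\begin{enumerate}[(F1)]
\item Let $\CA\subset \CB$ be the apartment of the maximal split subtorus of $T$. For $x\in\CA$, the lattice $\fg_{x,r}$ is the direct sum of
$$\ft_r=\{Z\in\ft(F)\mid v(\omega(Z))\geq r\text{ for every fundamental weight }\omega\}$$
and of lattices in the relative root spaces. A given nonzero root vector lies in $\fg_{x,r}$ (resp.\ in $\fg^*_{x,r}$) exactly when $x$ lies in a certain closed half-space of $\CA$.

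\item Let $\iota:\SL_n\to G$ be an $F$-homomorphism that maps the diagonal torus into $T$ and each root group isomorphically onto a root group of $T$. The Bruhat--Tits valuations of $G$ restrict to valuations of the root datum of $\SL_n$. Thus, for all real numbers $u_1,\ldots,u_n$, there is $x\in\CA$ such that, for $i\neq j$ and $c\in F$,
$$d\iota(cE_{ij})\in\fg_{x,r}\iff v(c)+u_i-u_j\geq r.$$

\item Let $F'/F$ be a finite tamely ramified Galois extension. Then $\CB$ is the set of Galois-fixed points of the building of $G_{F'}$. For $x\in\CB$, the lattices $\fg_{x,r}$ and $\fg^*_{x,r}$ are the intersections with $\fg(F)$ of the corresponding lattices over $F'$.

\item For fixed $x$ and $r$ large enough, $\exp(\fg_{x,r})=G_{x,r}$.
\end{enumerate}

Facts (F1) and (F2) also hold over finite extensions of $F$. Any two points of the building lie in a common apartment. Hence, by (F1), for fixed $Z$ and $r$ the set of $x$ such that $Z\in\fg_{x,r}$ (resp.\ $Z\in\fg^*_{x,r}$) is closed and convex.

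\subsection{A stability lemma}

The next lemma is a variant of known properties of the Moy--Prasad domains, see \cite{AD,BKV}. We include a proof, to make it clear that no hypothesis on $p$ is needed.

\begin{lem}\label{lem stable}
Fix $r\in\mathbb{R}$, and let $(\Lambda_x)_x$ be one of the two families $(\fg_{x,r})_x$ and $(\fg^*_{x,r})_x$. Let $L/F$ be a finite tamely ramified Galois extension and $M\in\fg(L)$ be semisimple with $\chi(M)\in\fc(F)$. Assume that $M$ lies in one of the lattices of the corresponding family over $L$. Then there is a neighborhood $U$ of $\chi(M)$ in $\fc(F)$ such that every regular semisimple $Z\in\fg(F)$ with $\chi(Z)\in U$ lies in $\bigcup_{x\in\CB}\Lambda_x$.
\end{lem}

\begin{proof}
Otherwise there are regular semisimple elements $Z_n\notin\bigcup_x\Lambda_x$ with $\chi(Z_n)\to\chi(M)$. There are finitely many $G(F)$-conjugacy classes of Cartan subalgebras, and $\chi$ is finite, hence proper, on each of them. After conjugating and passing to a subsequence, we may therefore assume that $Z_n$ tends to a semisimple $Z\in\fg(F)$ with $\chi(Z)=\chi(M)$.

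The elements $Z$ and $M$ are conjugate over $\oF$, and the centralizer of $M$ is connected. By Steinberg's theorem \cite{St}, a connected linear group has trivial $H^1$ over the maximal unramified extension of $L$. Hence $Z$ and $M$ are conjugate over a finite unramified extension $F'$ of $L$, which is Galois and tame over $F$.

Consider the set of points $x$ of the building of $G_{F'}$ whose lattice contains $Z$. It is nonempty, closed, convex and stable under $\Gal(F'/F)$. It thus contains a fixed point, by the Bruhat--Tits fixed point theorem. By (F3), $Z\in\Lambda_x$ for some $x\in\CB$. As $\Lambda_x$ is open, it contains $Z_n$ for large $n$, a contradiction.
\end{proof}

\subsection{Endoscopic transfer}\label{S transfer}

Let $H$ be an endoscopic group of $G$, with Weyl group $W_H\subset W$ and adjoint quotient $\chi_H:\fh\to\fc_H$. The natural morphism $\nu:\fc_H\to\fc$ is finite of degree $[W:W_H]$, and it commutes with the actions of $\mathbb{G}_m$ induced by scaling. We call $t\in\fc_H(F)$ \emph{$G$-regular} if $\nu(t)$ is the image of a regular semisimple element. We give $\fh$ the invariant form that agrees with $\langle\cdot,\cdot\rangle$ on Cartan subalgebras, and use it to define the Fourier transform on $\fh(F)$.

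Fix Haar measures on the affine spaces $\fc(F)$ and $\fc_H(F)$. Dividing the measures of $\fg(F)$ and $\fh(F)$ by them gives positive measures $\mu_c$ and $\mu_t$ on the regular semisimple fibers of $\chi$ and $\chi_H$. On each rational orbit, these are the usual orbital integrals normalized by the square root of the Weyl discriminant, for compatible measures on the tori.

Let $\Delta(t,Z)$ be the Langlands--Shelstad transfer factor for Lie algebras, without the discriminant term \cite{LS,W97}. It is defined for $G$-regular $t$ and $Z\in\fg(F)$ with $\chi(Z)=\nu(t)$, and it is invariant under $G(F)$-conjugation of $Z$. For $f\in C_c^\infty(\fg(F))$ and $f'\in C_c^\infty(\fh(F))$, set
$$J(t,f)=\int_{\chi(Z)=\nu(t)}\Delta(t,Z)f(Z)\,d\mu_{\nu(t)}(Z),\qquad S(t,f')=\int_{\chi_H(Z)=t}f'(Z)\,d\mu_t(Z).$$
We say that $f'$ is a \emph{transfer} of $f$ if $S(t,f')=J(t,f)$ for all $G$-regular $t$. By the definition of $\mu_t$, for every locally constant function $\theta$ on $\fc_H(F)$ we have
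\begin{equation}\label{Weyl}
\int_{\fh(F)}f'(Z)\theta(\chi_H(Z))\,dZ=\int_{\fc_H(F)}S(t,f')\theta(t)\,dt.
\end{equation}

We need two theorems, both valid over every $p$-adic field. Waldspurger \cite{W97} deduced the first one from the fundamental lemma for Lie algebras in large residual characteristic, which is known by \cite{Ngo,W06}.

\begin{thm}[Waldspurger]\label{thm Wald}
Every $f\in C_c^\infty(\fg(F))$ has a transfer. There is a constant $c\neq0$ such that, whenever $f'$ is a transfer of $f$, the function $\widehat{f'}$ is a transfer of $c\widehat f$.
\end{thm}

By a \emph{Kostant set} we mean a set $\CK=X_-+\mathfrak{b}(F)$, where $X_-\in\fg(F)$ is a sum of nonzero root vectors, one for the negative of each simple root. By \cite{Kos}, $\chi:\CK\to\fc(F)$ is a surjective submersion and $\Ad(G(F))\CK$ is open. Note that $b\CK$ is again a Kostant set for every $b\in F^\times$.

\begin{thm}[{Kottwitz \cite[Theorem 5.1]{Ko}}]\label{thm Kott}
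Let $\CK$ be a Kostant set. Then $\Delta(t,Z)$ takes the same nonzero value on all the pairs $(t,Z)$ with $Z\in\CK$ for which it is defined.
\end{thm}

\section{Two commuting elements}\label{S elements}

\subsection{The endoscopic group}

Let $\omega_1,\ldots,\omega_p$ be the fundamental weights attached to
\begin{itemize}
\item the two end nodes exchanged by $\Gamma$, in types ${}^2A_n$, ${}^2D_n$ and ${}^2E_6$;
\item the three outer nodes, in types ${}^3D_4$ and ${}^6D_4$.
\end{itemize}
They are minuscule and form one $\Gamma$-orbit. Let $\alpha_1,\ldots,\alpha_p$ be the corresponding simple roots, and write $\gamma\omega_i=\omega_{\gamma(i)}$ for $\gamma\in\Gamma$. We number the $F$-embeddings $\sigma_i:E\to\oF$ so that $\gamma\sigma_i=\sigma_{\gamma(i)}$. Then, for each $Z\in\ft(F)$, there is a unique $Z_E\in E$ with $\omega_i(Z)=\sigma_i(Z_E)$ for all $i$.

Let $\zeta\in\mathbb{C}^\times$ have order $p$. Define a $\Gamma$-fixed element $\kappa$ of the dual torus $\mathrm{Hom}(X_*(T),\mathbb{C}^\times)$ by
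$$\kappa(\lambda)=\zeta^{(\omega_1+\cdots+\omega_p)(\lambda)}.$$
For a positive root $\alpha$, each of the $p$ integers $\omega_i(\alpha^\vee)$ is $0$ or $1$. Their sum is divisible by $p$ if and only if they are all equal. Therefore
$$\Phi_H:=\{\alpha\in\Phi\mid\kappa(\alpha^\vee)=1\}=\{\alpha\in\Phi\mid \omega_1(\alpha^\vee)=\cdots=\omega_p(\alpha^\vee)\}.$$
The group $\Gamma$ preserves $\Phi_H$ and its positive roots. We let $H$ be the quasi-split group with maximal torus $T$ and root system $\Phi_H$. It is an endoscopic group of $G$, attached to $\kappa$. For instance, $H\simeq\mathrm{U}(1,1)$ when $G=\SU_3$.

\subsection{The element $X_0$}

The elements $1,\varpi_E,\ldots,\varpi_E^{p-1}$ form an $F$-basis of $E$, and their valuations are distinct modulo $\mathbb{Z}$. Let $\xi\in E$ be such that $z\mapsto\tr_{E/F}(\xi z)$ is the coordinate on $\varpi_E$. Then
\begin{equation}\label{xi}
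\tr_{E/F}(\xi)=0,\qquad \tr_{E/F}(\xi\varpi_E)=1,\qquad \tr_{E/F}(\xi z)\in\fp\ \text{ if } v(z)>1/p.
\end{equation}
Consider the linear form
$$\ell=\sum_{i=1}^p\sigma_i(\xi)\,\omega_i$$
on $\ft$. It is defined over $F$, and $\ell(Z)=\tr_{E/F}(\xi Z_E)$ for $Z\in\ft(F)$. Since $\xi$ has trace zero, $\ell$ vanishes on the coroots of $H$. It is therefore $W_H$-invariant, and we also regard it as a function on $\fc_H$, homogeneous of degree one.

Define $X_0\in\ft(F)$ by $\langle X_0,Z\rangle=\ell(Z)$ for $Z\in\ft$.

\begin{lem}\label{lem X0}
As an element of $\fh(F)$, $X_0$ is central and $\langle X_0,Z\rangle=\ell(\chi_H(Z))$ for all $Z\in\fh(F)$. As an element of $\fg(F)$, $X_0$ belongs to $\fg^*_{x,-1/p}$ for every $x\in\CA$.
\end{lem}

\begin{proof}
The element $X_0$ is orthogonal to the coroots of $H$, so it is central in $\fh$. Hence $\langle X_0,\cdot\rangle$ is an invariant polynomial on $\fh$, and its restriction to $\ft$ is $\ell$. In $\fg$, the element $X_0$ is orthogonal to the root spaces, and $\ell(\ft_{(1/p)+})\subset\fp$ by \eqref{xi}. We conclude by (F1).
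\end{proof}

\subsection{The element $Y$}

We denote by $\varepsilon_i-\varepsilon_j$ the coroots of $\SL_p$, with indices in $\mathbb{Z}/p\mathbb{Z}$.

\begin{lem}\label{lem roots}
There exist a continuous cocycle $\gamma\mapsto w_\gamma$ of $\Gamma$ in $W_H$ and coroots $\beta_1,\ldots,\beta_p$ of $G$ such that, for the twisted action $\gamma*\lambda=w_\gamma\gamma(\lambda)$, the following holds.
\begin{enumerate}[(i)]
\item The twisted action has no nonzero fixed vector in $X_*(T)$.
\item $\gamma*\beta_i=\beta_{\gamma(i)}$ and $\ell(\beta_i)=\sigma_i(\xi)$ for all $\gamma$ and $i$.
\item There are $w\in W$ and $\iota:\SL_p\to G$ as in (F2) such that $w\beta_i=\iota\circ(\varepsilon_i-\varepsilon_{i+1})$ for all $i$.
\end{enumerate}
\end{lem}

\begin{proof}
We identify roots and coroots by the invariant inner product $(\cdot,\cdot)$ for which roots have square length $2$. Note that $\ell(\alpha_i)=\sigma_i(\xi)$. Note also that a subsystem of type $A_{p-1}$ fixed pointwise by $\Gamma$ generates a split subgroup of $G$, and so gives a homomorphism $\iota$ as in (F2).

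\emph{The case $p=2$.} Let $\epsilon:\Gamma\to\{\pm1\}$ be the character of $E/F$, and let $\tau$ be the diagram automorphism through which $\Gamma$ acts. The group $W_H$ is the stabilizer of $\omega_1-\omega_2$ in $W$. Take $\beta_1=\alpha_1$ and $\beta_2=-\alpha_1$. Then $\ell(\beta_2)=-\sigma_1(\xi)=\sigma_2(\xi)$. Property (iii) holds because $\beta_1$ is $W$-conjugate to the highest root, which is fixed by $\Gamma$. It remains to find a twisted action without fixed vectors such that $\gamma*\alpha_1=\epsilon(\gamma)\alpha_1$.

In types $A_n$, $E_6$, and $D_n$ with $n$ odd, the longest element of $W$ is $-\tau$. It fixes $\omega_1-\omega_2$, so it lies in $W_H$. We can thus take $\gamma*\lambda=\epsilon(\gamma)\lambda$.

In type $D_n$ with $n$ even, use the standard basis $e_1,\ldots,e_n$, with $\alpha_1=e_{n-1}+e_n$ and $\alpha_2=e_{n-1}-e_n$. Then $\omega_1-\omega_2=e_n$, the automorphism $\tau$ changes the sign of $e_n$, and $W_H$ contains the even sign changes of $e_1,\ldots,e_{n-1}$. Let $\eta$ be the unramified quadratic character of $\Gamma$. We let $\Gamma$ act on $e_1,\ldots,e_n$ by the characters
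$$\eta,\ \epsilon\eta,\ \epsilon,\ \ldots,\ \epsilon.$$
The product of the first $n-1$ of them is $\epsilon^{n-2}=1$, so this is a twist of the given action by a cocycle in $W_H$. All these characters are nontrivial, and the last two are equal to $\epsilon$ since $n\geq4$.

\emph{The case $p=3$.} Let $\alpha_0$ be the central simple root and set $e=(\alpha_1+\alpha_2+\alpha_3)/3$. Then
$$\Phi_H=\{\pm\alpha_0,\ \pm(\alpha_0+3e),\ \pm(2\alpha_0+3e)\}$$
is of type $A_2$ and is fixed pointwise by $\Gamma$. The vector $e$ is a minuscule weight of $\Phi_H$. Its orbit under $W_H\simeq S_3$ consists of three vectors $e_1,e_2,e_3$ with sum zero and $(e_i,e_j)=-1/3$ for $i\neq j$. The vectors $e_i'=\alpha_i-e$ are orthogonal to $\Phi_H$, have sum zero, and satisfy $(e_i',e_j')=-2/3$ for $i\neq j$.

Let $w_\gamma\in W_H$ be the element sending $e_i$ to $e_{\gamma(i)}$ for all $i$. The twisted action permutes both the $e_i$ and the $e'_i$ transitively, which gives (i).

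Set $\beta_i=e_i+e'_i$. This vector is $W_H$-conjugate to $e+e'_i=\alpha_i$. So it is a root and $\ell(\beta_i)=\ell(\alpha_i)$, which gives (ii).

Finally, the $\beta_i$ have sum zero and $(\beta_i,\beta_j)=-1$ for $i\neq j$. In $D_4$ there are $24\cdot8=\lvert W\rvert$ ordered pairs of roots with inner product $-1$. A base of $\Phi_H$ is such a pair, and its stabilizer in $W$ is trivial because no root is orthogonal to $\Phi_H$. Hence $W$ is transitive on these pairs, and (iii) holds with $\iota$ attached to $\Phi_H$.
\end{proof}

Let $T'$ be the twist of $T$ by the cocycle $w_\gamma$. It is anisotropic by (i), and
$$\ft'(F)=\{Z\in\ft(\oF)\mid w_\gamma\gamma(Z)=Z\ \text{ for all }\gamma\in\Gamma\}.$$
In particular $\chi_H(\ft'(F))\subset\fc_H(F)$. We put $z_i=\sigma_i(\varpi_E)$ and
$$Y=\sum_{i=1}^p z_i\beta_i,\qquad s=\frac1p+\delta.$$

\begin{prop}\label{prop Y}
We have $Y\in\ft'(F)$ and $\ell(Y)=1$. Moreover, $\chi(Y)$ has a neighborhood $U$ in $\fc(F)$ such that every regular semisimple $Z\in\fg(F)$ with $\chi(Z)\in U$ belongs to $\fg_{y,s}$ for some $y\in\CB$.
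\end{prop}

\begin{proof}
By Lemma \ref{lem roots}(ii), $Y$ is fixed by the twisted action and $\ell(Y)=\tr_{E/F}(\xi\varpi_E)=1$. By (iii),
$$wY=d\iota\big(\mathrm{diag}(y_1,\ldots,y_p)\big),\qquad y_i=z_i-z_{i-1}.$$
Each $y_i$ has valuation $s$.

Let $L=F$ if $E/F$ is Galois. Otherwise $p=3$, and we let $L$ be the quadratic extension of $F$ contained in the Galois closure of $E$. In both cases $L/F$ is tame, and $\Gal(\oF/L)$ permutes the $y_i$ cyclically and transitively. The $y_i$ are nonzero with sum zero, so they are not all equal. As $p$ is prime, they are then distinct. Write
$$\prod_i(X-y_i)=X^p+c_2X^{p-2}+\cdots+c_p,\qquad c_j\in L,\quad v(c_j)\geq js.$$
The companion matrix
$$A=\sum_{i=1}^{p-1}E_{i+1,i}-\sum_{j=2}^pc_jE_{p+1-j,p}\in\mathfrak{sl}_p(L)$$
is conjugate over $\oF$ to $\mathrm{diag}(y_1,\ldots,y_p)$. Hence $M=d\iota(A)$ is semisimple and $\chi(M)=\chi(Y)$.

Apply (F2) over $L$ with $u_i=is$. We have $u_{i+1}-u_i=s$ and $v(c_j)+u_{p+1-j}-u_p\geq s$. Thus $M\in\fg(L)_{x,s}$ for some point $x$ of the building of $G_L$, and Lemma \ref{lem stable} gives the neighborhood $U$.
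\end{proof}

\section{Harmonic analysis on the Lie algebra}\label{S Lie}

\subsection{The distributions $I(\varphi,\cdot)$}

For $X\in\fg_{\elli}$ and $f\in C_c^\infty(\fg(F))$, let $O_X(f)=\int_{G(F)}f(\Ad(g)X)\,dg$. This is a locally constant function of $X$. For $\varphi\in C_c^\infty(\fg_{\elli})$ we set
$$I(\varphi,f)=\int_{\fg(F)}\varphi(X)\,O_X(\widehat f)\,dX.$$
The elements $g$ such that $\Ad(g)\mathrm{Supp}(\varphi)$ meets a given compact set form a compact set. We may therefore exchange the two integrals and move the Fourier transform to $\varphi$. This gives
\begin{equation}\label{I dual}
I(\varphi,f)=\int_{G(F)}\int_{\fg(F)}f(Z)\,\widehat\varphi(\Ad(g)Z)\,dZ\,dg.
\end{equation}
In particular, $I(\varphi,f)=I(f,\varphi)$ when $f$ is also supported in $\fg_{\elli}$.

For $b\in F^\times$, let $R_bf(Z)=\lvert b\rvert^{-\dim\fg}f(b^{-1}Z)$. Then $\widehat{R_bf}(X)=\widehat f(bX)$, so that $I(R_b\varphi,f)=I(\varphi,R_bf)$. For a nonzero square $a\in\fp$, we define
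$$P_a=\prod_{d=0}^{\dim\fg}\big(1-\lvert a\rvert^dR_a\big)=1+\sum_{j\geq1}\lambda_jR_{a^j}.$$
This operator also satisfies $I(P_a\varphi,f)=I(\varphi,P_af)$.

\begin{lem}\label{lem germ}
For every $f\in C_c^\infty(\fg(F))$, the nilpotent orbital integrals of $\widehat{P_af}$ vanish. For every $\varphi\in C_c^\infty(\fg_{\elli})$, the distribution $I(P_a\varphi,\cdot)$ vanishes in a neighborhood of $0$.
\end{lem}

\begin{proof}
Since $a$ is a square, the homogeneity of nilpotent orbital integrals \cite{HC} gives
$$\mu_{\CO}(\widehat{R_af})=\lvert a\rvert^{-\dim\CO/2}\mu_{\CO}(\widehat f).$$
So the factor of $P_a$ with $d=\dim\CO/2$ kills $\widehat\mu_{\CO}$. This is the first claim.

The distribution $I(\varphi,\cdot)$ is the Fourier transform of an invariant distribution whose support is compact modulo conjugation. By Harish-Chandra \cite[Theorem 5.11]{HC}, it agrees with a linear combination of the $\widehat\mu_{\CO}$ on some lattice $\Lambda$. If $f$ is supported in $\Lambda$ then so is $P_af$, and hence $I(P_a\varphi,f)=I(\varphi,P_af)=0$.
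\end{proof}

\subsection{A vanishing result}

For $f\in C_c^\infty(\fg(F))$, define a finitely supported function $m_f$ on $F/\fp$ by
$$m_f(b)=\int_{\{t\in\fc_H(F)\,\mid\,\ell(t)\in b+\fp\}}J(t,f)\,dt.$$
We also set
$$\CS=C_c^\infty(\fg_{\elli}\cap\fg^*_{-1/p}).$$

\begin{prop}\label{prop vanishing}
Let $f\in C_c^\infty(\fg_{\elli})$. If $I(\varphi,f)=0$ for every $\varphi\in\CS$, then $m_f=0$.
\end{prop}

\begin{proof}
By hypothesis, $O_X(\widehat f)=0$ for all $X\in\fg_{\elli}\cap\fg^*_{-1/p}$. The function $f$ vanishes on every proper parabolic subalgebra, so its constant terms are zero. Constant terms commute with the Fourier transform. Hence the orbital integrals of $\widehat f$ also vanish at all the regular semisimple elements that are not elliptic. Thus they vanish at every regular semisimple element of $\fg^*_{-1/p}$.

Let $f^H$ be a transfer of $f$ and let $u\in\fo$. By Lemma \ref{lem X0}, we may apply Lemma \ref{lem stable} to the semisimple element $uX_0$ and the family $(\fg^*_{x,-1/p})_x$. We obtain a compact open neighborhood $V$ of $\chi_H(uX_0)$ in $\fc_H(F)$ such that $J(t,\widehat f)=0$ for all $G$-regular $t\in V$. By Theorem \ref{thm Wald}, $S(t,\widehat{f^H})=0$ for these $t$.

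It follows that the function
$$f'=\widehat{f^H}\cdot\mathbf{1}_{\chi_H^{-1}(V)}$$
is a transfer of $0$. By Theorem \ref{thm Wald} again, so is $\widehat{f'}$. Fourier inversion, Lemma \ref{lem X0} and \eqref{Weyl} now give
$$\widehat{f^H}(uX_0)=f'(uX_0)=\int_{\fc_H(F)}S(t,\widehat{f'})\,\psi(-u\ell(t))\,dt=0.$$
On the other hand, Lemma \ref{lem X0} and \eqref{Weyl} also give
$$\widehat{f^H}(uX_0)=\int_{\fc_H(F)}J(t,f)\,\psi(u\ell(t))\,dt=\sum_{b\in F/\fp}m_f(b)\,\psi(ub).$$
Every character of $F/\fp$ has the form $b\mapsto\psi(ub)$ with $u\in\fo$. Therefore $m_f=0$.
\end{proof}

\subsection{Construction of test functions}

\begin{thm}\label{thm Lie}
There exist a point $y\in\CB$, a nonzero square $a\in\fp$, an integer $n\geq(q^{\lceil\delta\rceil}-1)/\lvert W\rvert$, and functions $f_1,\ldots,f_n,\varphi_1,\ldots,\varphi_n\in C_c^\infty(\fg_{\elli})$ such that:
\begin{enumerate}[(i)]
\item $f_1$ is supported in $\fg_{y,s}$, and every $f_i$ is supported in $\fg_{y,(1/p)+}$;
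\item every $\varphi_j$ is supported in $\fg^*_{x_j,-1/p}$ for some $x_j\in\CB$;
\item the matrix $\big(I(P_a\varphi_j,f_i)\big)_{i,j}$ is invertible.
\end{enumerate}
\end{thm}

\begin{proof}
Set $k=\lceil\delta\rceil\geq1$, and let $U$ be as in Proposition \ref{prop Y}. Choose $Y'\in\ft'(F)$, regular in $\fg$ and so close to $Y$ that $\chi(Y')\in U$ and $\ell(Y')\in1+\fp^k$. Put $t_0=\chi_H(Y')\in\fc_H(F)$.

Fix a Kostant set $\CK$ and an element $Z_0\in\CK$ with $\chi(Z_0)=\nu(t_0)$. Then $Z_0=\Ad(g)Y'$ for some $g\in G(\oF)$. As $Y'$ is regular, $g^{-1}\gamma(g)$ normalizes $T$ and represents $w_\gamma$. The centralizer of $Z_0$ is therefore $F$-isomorphic to $T'$, so $Z_0\in\fg_{\elli}$. By Proposition \ref{prop Y}, $Z_0\in\fg_{y,s}$ for some $y\in\CB$.

Let $\Omega$ be a compact open neighborhood of $Z_0$ with
$$\Omega\subset\fg_{\elli}\cap\fg_{y,s}\cap\Ad(G(F))\CK,$$
and let $C=\{t\in\fc_H(F)\mid\nu(t)\in\chi(\Omega)\}$. The map $\nu$ is proper and its fibers have at most $\lvert W\rvert$ points. So $C$ is compact and, after shrinking $\Omega$, the set $\ell(C)$ meets at most $\lvert W\rvert$ cosets of $\fp^k$.

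For $b\in\fp^{1-k}\setminus\fp$, put $f^b=R_b\mathbf{1}_\Omega$. Since $v(b)\geq1-k>-\delta$, this function is supported in $\fg_{\elli}\cap\fg_{y,(1/p)+}$. We claim that
\begin{equation}\label{claim}
\text{the support of $m_{f^b}$ contains $b+\fp$ and has at most $\lvert W\rvert$ elements.}
\end{equation}
Indeed, $J(\cdot,f^b)$ is supported in $b\cdot C$, and $\ell(b\cdot C)=b\,\ell(C)$ meets at most $\lvert W\rvert$ cosets of $\fp$. This is the second assertion. For the first, note that $b\Omega\subset\Ad(G(F))(b\CK)$. By Theorem \ref{thm Kott}, $J(t,f^b)$ is a nonzero constant times the volume $\mu_{\nu(t)}(b\Omega)$. This volume is nonnegative. It is positive for $t$ near $b\cdot t_0$, because $\chi$ is a submersion at $bZ_0$. As $\ell(b\cdot t_0)\in b+\fp$, we get $m_{f^b}(b)\neq0$.

We now choose elements $b_1,\ldots,b_n$ of $\fp^{1-k}\setminus\fp$ inductively. We start with $b_1=1$ and, as long as this is possible, we take $b_{i+1}$ whose class lies outside the supports of $m_{f^{b_1}},\ldots,m_{f^{b_i}}$. There are $q^k-1$ nonzero classes in $\fp^{1-k}/\fp$, so \eqref{claim} gives $n\geq(q^k-1)/\lvert W\rvert$. Put $f_i=f^{b_i}$. These functions satisfy (i), and the matrix $(m_{f_i}(b_j))_{i,j}$ is triangular with nonzero diagonal entries.

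Choose the square $a\in\fp$ so small that $a\,\fp^{1-k}\ell(C)\subset\fp$. For $j\geq1$, the function $J(\cdot,R_{a^j}f_i)$ is supported in $(a^jb_i)\cdot C$, on which $\ell$ takes values in $\fp$. Hence $m_{P_af_i}$ and $m_{f_i}$ agree on the nonzero classes of $F/\fp$. In particular, the functions $m_{P_af_i}$ are linearly independent.

By Proposition \ref{prop vanishing}, applied to linear combinations of the $P_af_i$, the $n$ linear forms
$$\varphi\in\CS\mapsto I(\varphi,P_af_i)=I(P_a\varphi,f_i)$$
are then linearly independent. The space $\CS$ is spanned by functions supported in a single lattice $\fg^*_{x,-1/p}$. We can therefore choose $\varphi_1,\ldots,\varphi_n$ satisfying (ii) and (iii).
\end{proof}

\subsection{Proof of Theorem \ref{thm homog}}

By Theorem \ref{thm Lie}, there is $j$ with $I(P_a\varphi_j,f_1)\neq0$. Let $h=\widehat{P_a\varphi_j}$. The function $P_a\varphi_j$ is supported in $\fg^*_{x_j,-1/p}$, so $h$ is invariant under translation by $\fg_{x_j,(1/p)+}$. Its nilpotent orbital integrals vanish by Lemma \ref{lem germ}. On the other hand,
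$$\int_{\fg(F)}f_1(Z)\,O_Z(h)\,dZ=I(f_1,P_a\varphi_j)=I(P_a\varphi_j,f_1)\neq0.$$
Hence $O_Z(h)\neq0$ for some $Z\in\fg_{\elli}\cap\fg_{y,s}$. The distribution $O_Z$ belongs to $J(\fg_{(1/p)+})$, so \eqref{homog} fails for $r=1/p$. Scaling by powers of $\varpi$ gives the other values of $r$. \qed

\section{Application to supercuspidal representations}\label{S group}

\subsection{Lifting of cusp forms}

Fix a $G(F)$-invariant open neighborhood $\mathcal{U}$ of $0$ in $\fg(F)$ on which $\exp$ is an equivariant, measure preserving homeomorphism onto an open subset of $G(F)$. For $f\in C_c^\infty(\fg(F))$ and $N$ large, define $f^{(N)}\in C_c^\infty(G(F))$ by
$$f^{(N)}(\exp Z)=f(\varpi^{-N}Z)\quad (Z\in\mathcal{U}),$$
and by $f^{(N)}=0$ outside $\exp(\mathcal{U})$.

We recall two facts due to Harish-Chandra \cite{HC70,HC}. First, let $\phi\in C_c^\infty(G(F))$ be a cusp form, meaning that $\int_{U_Q(F)}\phi(gu)\,du=0$ for all $g\in G(F)$ and every proper parabolic subgroup $Q$ with unipotent radical $U_Q$. If $\phi$ is bi-invariant under a compact open subgroup $K'$, then $\phi$ is a finite sum of matrix coefficients of irreducible supercuspidal representations having nonzero $K'$-fixed vectors.

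Second, let $\phi$ be a matrix coefficient of an irreducible supercuspidal representation $\pi$, of formal degree $d(\pi)$. Then, for every $\phi'\in C_c^\infty(G(F))$,
\begin{equation}\label{HC formula}
\int_{G(F)}\int_{G(F)}\phi'(g')\,\phi(gg'g^{-1})\,dg'\,dg=\frac{\phi(1)}{d(\pi)}\,\Theta_\pi(\phi').
\end{equation}

\begin{lem}\label{lem lift}
Let $x\in\CB$, let $\varphi\in C_c^\infty(\fg_{\elli}\cap\fg^*_{x,-1/p})$, and let $\Lambda\subset\fg(F)$ be a lattice. For every sufficiently large $N$, there is a linear combination $\Theta$ of characters of irreducible supercuspidal representations of depth at most $N+1/p$ such that
$$\Theta(f^{(N)})=I(\varphi,f)\qquad\text{for all } f\in C_c^\infty(\Lambda).$$
\end{lem}

\begin{proof}
The function $h=\widehat\varphi$ is invariant under $\Lambda'=\fg_{x,(1/p)+}$. Enlarging $\Lambda$, we may assume that it contains $\Lambda'$ and the support of $h$. For $N$ large, we have $\varpi^N\Lambda\subset\mathcal{U}$, and the Campbell--Hausdorff formula shows that:
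\begin{itemize}
\item $K=\exp(\varpi^N\Lambda)$ is a group, and $K'=\exp(\varpi^N\Lambda')$ is a normal subgroup of it;
\item the logarithm induces an isomorphism $K/K'\simeq\varpi^N\Lambda/\varpi^N\Lambda'$.
\end{itemize}
Thus $h^{(N)}$ is supported in $K$ and bi-invariant under $K'$. By (F4), $K'=G_{x,(N+1/p)+}$.

Let us check that $h^{(N)}$ is a cusp form. Let $Q$ be a proper parabolic subgroup, with Lie algebra $\mathfrak{q}$, and let $\mathfrak{u}$ be the Lie algebra of $U_Q$. The integral of $h^{(N)}$ over $gU_Q(F)$ vanishes unless this coset meets $K$. So we may assume that $g=\exp(\varpi^NZ)$ with $Z\in\Lambda$. We have $K\cap U_Q(F)=\exp(\varpi^N\Lambda\cap\mathfrak{u}(F))$, and $\exp$ carries Haar measures on $\mathfrak{u}(F)$ to Haar measures on $U_Q(F)$. Up to positive constants, the integral is therefore equal to
$$\int_{\Lambda\cap\mathfrak{u}(F)}h(Z+Z')\,dZ'=\int_{\mathfrak{u}(F)}h(Z+Z')\,dZ'=\int_{\mathfrak{q}(F)}\varphi(X)\psi(\langle X,Z\rangle)\,dX.$$
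This is zero, since $\varphi$ vanishes on $\mathfrak{q}(F)$.

By the two facts recalled above, the distribution
$$\phi'\mapsto\int_{G(F)}\int_{G(F)}\phi'(g')\,h^{(N)}(gg'g^{-1})\,dg'\,dg$$
is a linear combination of supercuspidal characters of depth at most $N+1/p$. Its value at $\phi'=f^{(N)}$ is
$$q^{-N\dim\fg}\int_{G(F)}\int_{\fg(F)}f(Z)\,h(\Ad(g)Z)\,dZ\,dg,$$
which equals $q^{-N\dim\fg}I(\varphi,f)$ by \eqref{I dual}. The lemma follows.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm main}]
We keep the notation of Theorem \ref{thm Lie}. Apply Lemma \ref{lem lift} to the functions $P_a\varphi_j$ and the lattice $\Lambda=\fg_{y,(1/p)+}$. For $N$ large and $r=N+1/p$, we get linear combinations $\Theta_1,\ldots,\Theta_n$ of supercuspidal characters of depth at most $r$. They vanish near $1$ by Lemma \ref{lem germ}, so they belong to $\mathcal{V}_r$. The matrix $(\Theta_j(f_i^{(N)}))_{i,j}$ is invertible, and the functions $f_i^{(N)}$ are supported in $G_{y,r+}$ by (F4). This proves the second part.

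Moreover, $f_1^{(N)}$ is supported in $G_{y,r+\delta}$. Hence one of the $\Theta_j$, say $\sum_{i=1}^mc_i\Theta_{\pi_i}$, vanishes on a compact open subgroup $K_0$ but not on $G_{y,r+\delta}$.

For a compact open subgroup $K$, let $V(K)\subset\mathbb{C}^m$ be the space of vectors $(d_i)$ such that $\sum_i d_i\Theta_{\pi_i}$ vanishes on $K$. It is defined by the equations
$$\sum_i d_i\dim\mathrm{Hom}_K(\tau,\pi_i)=0,$$
where $\tau$ runs over the irreducible smooth representations of $K$. These equations have integer coefficients, so $V(K)$ is spanned by integer vectors. Since $V(K_0)\not\subset V(G_{y,r+\delta})$, some $(d_i)\in\mathbb{Z}^m$ lies in the first space and not in the second. The representations
$$\Pi=\bigoplus_{d_i>0}\pi_i^{\oplus d_i},\qquad \Pi'=\bigoplus_{d_i<0}\pi_i^{\oplus(-d_i)}$$
are then isomorphic on $K_0$ and not on $G_{y,r+\delta}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor HMP}]
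Let $N$ be large, $r=N+1/p$, and let $\Pi$, $\Pi'$ be as above. Suppose that \eqref{LCE} holds on $\fg_{y,r+\delta}$ for every constituent of $\Pi\oplus\Pi'$. On this lattice, $(\Theta_\Pi-\Theta_{\Pi'})\circ\exp$ is then a linear combination of the $\widehat\mu_{\CO}$, and it vanishes near $0$. The germs of the $\widehat\mu_{\CO}$ at $0$ are linearly independent \cite{HC}. So $\Theta_\Pi=\Theta_{\Pi'}$ on $G_{y,r+\delta}$, a contradiction.

Hence, for each large $N$, there is an irreducible supercuspidal representation $\pi_N$ with $\rho(\pi_N)\leq N+1/p$ whose expansion fails on
$$\fg_{y,N+1/p+\delta}\subset\fg_{y,\rho(\pi_N)+\delta}.$$
A given representation can be $\pi_N$ for only finitely many $N$, because its expansion holds on some neighborhood of $0$. As $G$ is semisimple, it has only finitely many irreducible supercuspidal representations of depth below a given bound. Therefore $\rho(\pi_N)\to\infty$.
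\end{proof}

\end{document}
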